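\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Stein--Tomas inequalities at even exponents]{Stein--Tomas inequalities at even exponents for manifolds of arbitrary co-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every quadratic manifold and every even integer $q$, the $L^2\to L^q$ norm of the extension operator is comparable to its value on anisotropic Knapp examples. For polynomial submanifolds of any dimension and co-dimension with the affine measure, we prove the uniform endpoint Stein--Tomas inequality whenever its exponent is an even integer. In the remaining cases we reach the next even integer. The proof combines a Brascamp--Lieb type transversality condition with an anisotropic rescaling that varies from point to point.
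\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $d,n\geq 1$ and $m=d+n$. Given linearly independent real quadratic forms $\Q=(Q_1,\dots,Q_n)$ on $\R^d$, put
$$E^{\Q}f(x,y):=\int_{[0,1]^d}e\big(x\cdot\xi+y\cdot \Q(\xi)\big)f(\xi)\,d\xi,\qquad (x,y)\in\R^d\times\R^n .$$
The restriction problem asks for which $r$ and $q$ one has
\begin{equation}\label{res}
\|E^{\Q}f\|_{L^q(\R^m)}\lesssim \|f\|_{L^r}.
\end{equation}
The case $r=2$ is the Stein--Tomas problem. It is classical for $n=1$, and open in general for higher co-dimension.

The basic obstruction comes from characteristic functions of ellipsoids. Identify each $Q_j$ with its symmetric matrix. For $M\in GL_d(\R)$ and $b\in\R$, define
$$\Delta(M):=\det\Big(\operatorname{tr}\big(M^\top Q_iM\,M^\top Q_jM\big)\Big)_{1\le i,j\le n}^{1/2},\qquad
\K_b(\Q):=\sup_{\|M\|\le1}\frac{|\det M|^{b-1}}{\Delta(M)} .$$
Then (\ref{res}) forces $\K_{q/r'}(\Q)<\infty$, and $\K_b(\Q)$ is finite exactly when $b\ge b(\Q)$, for some rational number $b(\Q)\geq 1+2n/d$ (Lemma \ref{knapp}). The equality $b(\Q)=1+2n/d$ means that
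$$\inf_{M\in SL_d(\R)}\Delta(M)>0 .$$
Following Gressman \cite{Gr19}, we then call $\Q$ \emph{well-curved}. The question is whether Knapp examples are the only obstruction when $r=2$. In particular, does every well-curved $\Q$ satisfy the Stein--Tomas inequality at the best possible exponent $q=2+4n/d$?

We recall what is known. Christ \cite{C82} and Mockenhaupt \cite{M96} reached this exponent under the (CM) condition, an integrability condition on $\det(\sum y_jQ_j)$. For $n=2$ it is equivalent to well-curvedness \cite{DMV}. For $n\geq3$ the determinant may vanish identically for a well-curved $\Q$, and the $TT^*$ method is then not sharp. The decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZK} gives the best exponent, with an $R^\epsilon$ loss, for strongly non-degenerate forms. These conditions are compared in \cite{CLMP}, and non-sharp estimates for all $\Q$ are proved in \cite{GGO}. For $d=3$ and $n=2$, Cao, Miao and Wang \cite{CMW} found the Stein--Tomas exponent of every degenerate surface in the classification of Guo and Oh \cite{GO}, again with an $R^\epsilon$ loss.

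Our first result answers the question at every even exponent, for all $d$, $n$ and $\Q$.

\begin{theorem}\label{th1}
Let $q$ be a positive even integer and $1<r\le2$. Then
$$\|E^{\Q}\|_{L^r([0,1]^d)\to L^q(\R^m)}^q\sim \K_{q/r'}(\Q),$$
with constants depending only on $d,n,q,r$.
\end{theorem}

\begin{corollary}\label{cor1}
Let $r=2$.
\begin{itemize}
\item[(1)] For even $q$, $(\ref{res})$ holds if and only if $q\ge 2b(\Q)$. Hence the Stein--Tomas exponent of $\Q$ lies between $2b(\Q)$ and $2\lceil b(\Q)\rceil$.
\item[(2)] If $d$ divides $2n$, then $(\ref{res})$ holds with $q=2+4n/d$ if and only if $\Q$ is well-curved.
\item[(3)] If $q$ is even and $\|E^{\Q}f\|_{L^q(B_R)}\lesssim_\epsilon R^\epsilon\|f\|_{L^2}$ for all $\epsilon>0$ and $R\geq1$, then $(\ref{res})$ holds.
\end{itemize}
\end{corollary}

For example, (3) removes the factor $R^\epsilon$ from the $L^6$ estimates in \cite[Section 7]{CMW}.

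The method is not tied to quadratic forms. Let $\Phi:\R^d\to\R^m$ be a polynomial map. List the non-constant monomials in $d$ variables by increasing degree, let $\kappa_1\le\dots\le\kappa_m$ be the degrees of the first $m$, and put $H:=\kappa_1+\dots+\kappa_m$. For a matrix $X$ with columns $X_1,\dots,X_d$, write $\partial_X^\alpha:=\prod_i(X_i\cdot\nabla)^{\alpha_i}$. Define
\begin{equation}\label{aff}
w_\Phi(\xi):=\inf_{X\in SL_d(\R)}\ \max_{|\alpha_j|=\kappa_j}\big|\det\big(\partial_X^{\alpha_1}\Phi(\xi),\dots,\partial_X^{\alpha_m}\Phi(\xi)\big)\big|^{d/H},
\end{equation}
where $\alpha_1,\dots,\alpha_m$ are multi-indices, and set $d\mu_\Phi:=w_\Phi\,d\xi$. Up to a bounded factor this is the affine measure of \cite{Gr19}. It is affine arclength for curves and affine surface area for hypersurfaces. The affine Stein--Tomas problem asks whether the extension operator maps $L^2(\mu_\Phi)$ to $L^{2H/d}$, uniformly over polynomials of a given degree.

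For curves the answer is yes, by Dendrinos and Wright \cite{DW}; see also Stovall \cite{St}. For surfaces in $\R^3$, Carbery, Kenig and Ziesler \cite{CKZ} treated homogeneous polynomials, and Li \cite{Li} treated all polynomials with an arbitrarily small loss. Oberlin \cite{Ob} obtained uniform estimates for hypersurfaces in part of the range. We prove the following.

\begin{theorem}\label{th2}
Let $k\ge H/d$ be an integer and define $r$ by $r'=2kd/H$. For every polynomial map $\Phi:\R^d\to\R^m$ of degree at most $D$,
$$\Big\|\int_{\R^d}e\big(z\cdot\Phi(\xi)\big)f(\xi)\,d\mu_\Phi(\xi)\Big\|_{L^{2k}(\R^m)}\le C(d,m,D,k)\,\|f\|_{L^r(\mu_\Phi)} .$$
In particular, if $d$ divides $H$, the endpoint affine Stein--Tomas inequality $L^2(\mu_\Phi)\to L^{2H/d}$ holds uniformly.
\end{theorem}

The relation between $r$ and $k$ is sharp whenever $\mu_\Phi\neq0$. The condition $d\mid H$ holds, for instance, if $n\le d(d+1)/2$ and $d\mid 2n$, and also if $m=\binom{l+d}{d}-1$ for some $l\geq2$. So the affine problem is settled in infinitely many co-dimensions for each $d$.

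We do not settle either problem at exponents that are not even integers. There we only reach the next even integer. In particular, the affine Stein--Tomas problem for hypersurfaces with $d\ge3$, whose exponent is below $4$, is not solved here.

Transversality and rescaling also appear in the broad-narrow argument of \cite{CMW}. If the normal spaces over the relevant frequencies are transversal, they apply an estimate derived from the Brascamp--Lieb inequality. If not, the frequencies lie in a thin box, and they open this box by a rescaling, anisotropic when necessary, that is adapted to the normal form of $\Q$. For general $\Q$ the thin boxes come in continuous families, and summing over them loses a power. Instead of iterating, we choose a separate rescaling at every point, using the polynomial method.

We make this choice twice. In frequency space it is adapted to $f$, and it bounds $\|Ef\|_{2k}$ by the transversality of $k$ rescaled tangent planes. In physical space it is adapted to the resulting positive quantity, and it reduces the problem to an inequality between measure and surface area.

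Several ingredients are borrowed. The rescaling is built from Guth's visibility theorem \cite{Gu}, and our volume bound extends the wedge product estimates of Zhang \cite{Zh} and Zorin-Kranich \cite{ZK} to product spaces. Section 4 is a variant of Gressman's treatment of Radon-like operators \cite{Gr21,Gr24}. Applying Cauchy--Schwarz on the fibers of a convolution is classical (see \cite{Fo}), and Euclidean volume bounds for algebraic fibers are used in this way in \cite{GHS}. The new step is to measure these fibers in a metric that depends on $f$.

\vskip0.3cm

\noindent\textbf{Outline of paper.} Section 2 collects the tools. In Section 3 we construct the variable rescaling. Section 4 proves a Kakeya type estimate under a transversality condition, and Section 5 deduces an extension estimate from it. In Section 6 we verify the condition for quadratic manifolds and for the affine measure. Section 7 completes the proofs.

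\vskip0.3cm

\noindent\textbf{Notation.} We write $e(t):=e^{2\pi it}$, and $r'$ for the dual exponent of $r$. The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on dimensions, degrees and exponents, unless stated otherwise; $A\sim B$ means $A\lesssim B\lesssim A$. We use $|F|$ for Lebesgue measure, $\mathcal H^j$ for Hausdorff measure, and $B^N$ for the closed unit ball of $\R^N$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{HS}$. For a polynomial $P$, $Z(P)$ is the set of zeros at which $\nabla P\ne0$, and $\mathbf n_P:=\nabla P/|\nabla P|$.

\section{Preliminaries}

\noindent 2.1. \textbf{Knapp examples.}

\begin{lemma}\label{knapp}
\begin{itemize}
\item[(1)] For $1< r,q<\infty$, we have $\|E^{\Q}\|_{L^r\to L^q}^q\gtrsim\K_{q/r'}(\Q)$.
\item[(2)] There is a rational number $b(\Q)\ge1+2n/d$ such that $\K_b(\Q)<\infty$ if and only if $b\ge b(\Q)$. Moreover, $b(\Q)=1+2n/d$ if and only if $\Q$ is well-curved.
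\end{itemize}
\end{lemma}

\noindent\textit{Proof.} Let $\|M\|\le1$, let $c$ be the center of $[0,1]^d$, and let $f$ be the characteristic function of $c+\frac12MB^d$. Put $Q(y):=\sum y_jQ_j$. Then $|E^{\Q}f|\gtrsim|\det M|$ on
\begin{equation}\label{dual}
\Big\{(x,y):\ |M^\top(x+2Q(y)c)|\le\tfrac1{100},\ \ \|M^\top Q(y)M\|_{HS}\le\tfrac1{100}\Big\}.
\end{equation}
This set has measure $\sim|\det M|^{-1}\Delta(M)^{-1}$, which gives (1).

For $0<s\le1$, let $\varphi(s)$ be the minimum of $\Delta(M)$ over $\|M\|\le1$ and $|\det M|=s$. It is semialgebraic and, by compactness, bounded below on each $[s_0,1]$. By the Puiseux expansion, $\varphi(s)s^{1-b(\Q)}$ tends to a positive limit as $s\to0$, for some rational $b(\Q)$. The remaining claims follow from $\Delta(\lambda M)=\lambda^{2n}\Delta(M)$. \qed

\vskip0.3cm

\noindent 2.2. \textbf{Frames and the coarea formula.} A \emph{frame} on a cube $U\subset\R^N$ is a map $A:U\to GL_N(\R)$ that is constant on each piece of a finite partition of $U$ into boxes. It assigns the length $|A(\xi)v|$ to a tangent vector $v$ at $\xi$. We write $\vol_A$ for the induced volume on submanifolds. The frame $A$ induces the block diagonal frame $A^{(k)}$ on $U^k$.

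For a polynomial map $\Psi:\R^N\to\R^l$, put
$$J_A\Psi:=\det\big(d\Psi\,A^{-1}A^{-\top}d\Psi^\top\big)^{1/2},\qquad Z_\Psi(y):=\{\xi\in U:\Psi(\xi)=y,\ \operatorname{rank}d\Psi(\xi)=l\}.$$
The coarea formula, applied on each box after a linear change of variables, gives
\begin{equation}\label{coarea}
\int_U h\,(J_A\Psi)\,|\det A|\,d\xi=\int_{\R^l}\int_{Z_\Psi(y)}h\ d\vol_A\,dy .
\end{equation}
We allow $l=0$, with $J_A\Psi=1$ and $Z_\Psi=U$.

We will also use B\'ezout's theorem: a system of $N$ polynomial equations in $\R^N$ has at most as many non-degenerate solutions as the product of the degrees.\vskip0.3cm

\noindent 2.3. \textbf{Visibility.}

\begin{theorem}[\cite{Gu}, Section 6; see also \cite{CV}]\label{guth}
Let $\Lambda$ assign a positive integer to each of finitely many lattice unit cubes $\tau\subset\R^N$. There is a probability measure $\sigma$ on the real polynomials of degree $\lesssim(\sum_\tau\Lambda(\tau))^{1/N}$ such that, for each $\tau$,
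$$\Big|\Big\{v\in B^N:\ \int\!\!\int_{Z(P)\cap\tau}|v\cdot\mathbf n_P|\,d\mathcal H^{N-1}\,d\sigma(P)\le1\Big\}\Big|\lesssim\frac1{\Lambda(\tau)} .$$
\end{theorem}

In \cite{Gu}, $\sigma$ is the uniform measure on a small ball of polynomials, almost all of which have only regular zeros. For $N=1$, take one polynomial with $\Lambda(\tau)$ simple zeros in each $\tau$.

\section{A variable anisotropic rescaling}

We now rescale space so that a given weight becomes bounded, while algebraic varieties keep bounded volume.

\begin{proposition}\label{frame}
Let $U\subset\R^N$ be a closed cube of side length $\ell$. Let $g:U\to[0,\infty)$ be upper semicontinuous with $\int_U g\le1$. There is a frame $A$ on $U$ with the following properties.
\begin{itemize}
\item[(1)] $|\det A(\xi)|\ge g(\xi)$ and $|A(\xi)v|\ge|v|/\ell$ for all $\xi$ and $v$.
\item[(2)] For $k\ge1$, $0\le l\le kN$, every polynomial map $\Psi:\R^{kN}\to\R^l$ of degree at most $D$, and every $y$, the set $Z_\Psi(y)\subset U^k$ satisfies
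$$\vol_{A^{(k)}}\big(Z_\Psi(y)\big)\le C(N,k,D).$$
In particular, $\int_U|\det A|\lesssim1$.
\end{itemize}
\end{proposition}

\noindent\textit{Proof.} By dilation we may assume $U=[0,1]^N$. Divide $U$ into dyadic cubes $\tau$ of side length $\epsilon$, and let $g_\tau$ be the supremum of $g$ on the closure of $\tau$. By upper semicontinuity, $\sum_\tau\epsilon^Ng_\tau\le2$ if $\epsilon$ is small enough. Apply Theorem \ref{guth} at scale $\epsilon$ with $\Lambda(\tau)=\lceil g_\tau\rceil+1$. To the resulting measure add a unit mass at the polynomial
$$\prod_{a=1}^N\prod_{j=1}^{1/\epsilon}\big(\xi_a-(j-\tfrac12)\epsilon\big),$$
and call the sum $\sigma$. It has mass $2$ and is carried by polynomials of degree $\lesssim\epsilon^{-1}$.

Define a finite measure $\nu_\tau$ on the unit sphere, and a norm, by
$$\int\phi\,d\nu_\tau:=\epsilon^{1-N}\int\!\!\int_{Z(P)\cap\overline\tau}\phi(\mathbf n_P)\,d\mathcal H^{N-1}d\sigma(P),\qquad
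\|v\|_\tau:=\int|v\cdot\mathbf n|\,d\nu_\tau(\mathbf n).$$
The added polynomial gives $\|v\|_\tau\ge|v|$. So the unit ball of $\|\cdot\|_\tau$ lies in the set of Theorem \ref{guth}, and has measure $\lesssim1/\Lambda(\tau)$. By John's theorem there is a matrix $A_\tau$ with
$$\|v\|_\tau\le|A_\tau v|\lesssim\|v\|_\tau,\qquad|\det A_\tau|\ge\Lambda(\tau).$$
Set $A=A_\tau$ on $\tau$. This gives (1).

Each row $\omega$ of $A_\tau$ satisfies $|\omega\cdot v|\lesssim\|v\|_\tau$. By the Hahn--Banach theorem in $L^1(\nu_\tau)$,
\begin{equation}\label{rows}
\omega=\int\phi(\mathbf n)\,\mathbf n\,d\nu_\tau(\mathbf n)\qquad\text{for some }|\phi|\lesssim1 .
\end{equation}

We turn to (2). The set $Z:=Z_\Psi(y)$ has dimension $j=kN-l$. If $j=0$, apply B\'ezout's theorem. Suppose $j\ge1$. Write points of $U^k$ as $\boldsymbol\xi=(\xi^1,\dots,\xi^k)$. Let $e_1,\dots,e_j$ be a Euclidean orthonormal basis of $T_{\boldsymbol\xi}Z$, with components $e_a=(e_a^1,\dots,e_a^k)$. By the Cauchy--Binet formula and (\ref{rows}), the density of $\vol_{A^{(k)}}$ with respect to $\mathcal H^j$ is
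$$\lesssim\sum_{i_1,\dots,i_j=1}^k\int\!\cdots\!\int\big|\det(\mathbf n_s\cdot e_a^{i_s})_{s,a}\big|\prod_{s=1}^jd\nu_{\tau(\xi^{i_s})}(\mathbf n_s),$$
where $\tau(\xi)$ is the cube containing $\xi$. Fix $i_1,\dots,i_j$. Since $\overline{\tau(\xi)}\subset\xi+[-\epsilon,\epsilon]^N$, the integral over $Z$ of the corresponding term is at most
\begin{equation}\label{crofton}
\epsilon^{j(1-N)}\int\Big(\int_{W}\big|\det(\mathbf n_{P_s}(\eta_s)\cdot e_a^{i_s})_{s,a}\big|\,d\mathcal H^{jN}\Big)\,d\sigma(P_1)\cdots d\sigma(P_j).
\end{equation}
Here $W$ is the set of $(\boldsymbol\xi,\eta_1,\dots,\eta_j)\in Z\times Z(P_1)\times\dots\times Z(P_j)$ for which every
$$u_s:=\eta_s-\xi^{i_s}$$
lies in $[-\epsilon,\epsilon]^N$.

The tangent space of $Z(P_s)$ is $\mathbf n_{P_s}^\perp$. Hence the integrand in (\ref{crofton}) is the Jacobian of the map $(u_1,\dots,u_j):W\to\R^{jN}$. A preimage of $(u_1,\dots,u_j)$ with non-zero Jacobian is determined by $\boldsymbol\xi$, and $\boldsymbol\xi$ is then a non-degenerate solution of
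$$\Psi(\boldsymbol\xi)=y,\qquad P_s(\xi^{i_s}+u_s)=0,\quad s=1,\dots,j .$$
There are $\lesssim\epsilon^{-j}$ such solutions. By the area formula, (\ref{crofton}) is therefore $\lesssim\epsilon^{j(1-N)}\epsilon^{jN}\epsilon^{-j}=1$. \qed

\section{A Kakeya type estimate}

In Sections 4 and 5, $\Phi:\R^d\to\R^m$ is a polynomial map of degree at most $D$. We let $d\mu=w\,d\xi$, where $w:[0,1]^d\to[0,\infty)$ is upper semicontinuous. For $L\in GL_m(\R)$ and measurable $F\subset[0,1]^d$, let
$$\A_L(F):=\int_F\det\big(I_d+d\Phi^\top L^\top L\,d\Phi\big)^{1/2}d\xi .$$
This is the area of the graph of $L\Phi$ over $F$.

\begin{definition}\label{trans}
Let $b\geq1$, $0<\theta\le1$ and $\K>0$. We call $(\Phi,\mu)$ \emph{$(b,\theta,\K)$-transverse} if, for all $L$ and $F$,
\begin{equation}\label{iso}
\Big(\frac{|\det L|\,\mu(F)^b}{\K}\Big)^{\theta}\le\A_L(F).
\end{equation}
\end{definition}

This is our form of Brascamp--Lieb transversality. It says that no linear change of variables of given determinant can shrink all the tangent planes over a set of large measure.

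For a frame $A$ on $[0,1]^d$ and $z\in\R^m$, define
\begin{equation}\label{Fz}
F_z:=\big\{\xi\in[0,1]^d:\ |A(\xi)^{-\top}\nabla(z\cdot\Phi)(\xi)|\le1\big\}.
\end{equation}
These are the frequencies at which the phase $z\cdot\Phi$ is nearly stationary after rescaling by $A$.

\begin{proposition}\label{kakeya}
Let $(\Phi,\mu)$ be $(b,\theta,\K)$-transverse. Let $A$ be a frame on $[0,1]^d$ with $|A(\xi)v|\ge|v|$ and $\int|\det A|\lesssim1$. Then
$$\int_{\R^m}\mu(F_z)^b\,dz\lesssim\K .$$
\end{proposition}

\noindent\textit{Proof.} Let $V\subset\R^m$ be a closed cube and $I:=\int_V\mu(F_z)^bdz$. It suffices to bound $I$ independently of $V$, and we may assume $I>0$. The function $z\mapsto\mu(F_z)$ is bounded, and it is upper semicontinuous by Fatou's lemma. Proposition \ref{frame} gives a frame $B$ on $V$ such that
\begin{equation}\label{B}
|\det B(z)|\ge\mu(F_z)^b/I ,
\end{equation}
and such that every affine subspace meets $V$ in $\vol_B$-measure $\lesssim1$.

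Fix $\xi$. For $S\subset\{1,\dots,d\}$, consider the linear map
$$\ell_{\xi,S}(z):=\big(z\cdot\partial_i\Phi(\xi)\big)_{i\in S}.$$
If $\xi\in F_z$, then $\ell_{\xi,S}(z)$ lies in a coordinate projection of the ellipsoid $A(\xi)^\top B^d$. All singular values of $A(\xi)$ are at least $1$, so this projection has measure $\lesssim|\det A(\xi)|$. The fibers of $\ell_{\xi,S}$ are affine subspaces, so (\ref{coarea}) gives
\begin{equation}\label{onexi}
\int_{\{z\in V:\ \xi\in F_z\}}(J_B\ell_{\xi,S})\,|\det B(z)|\,dz\lesssim|\det A(\xi)| .
\end{equation}

The numbers $(J_B\ell_{\xi,S})^2$ are the principal minors of $d\Phi^\top B^{-1}B^{-\top}d\Phi$. Therefore
$$\det\big(I_d+d\Phi^\top B^{-1}B^{-\top}d\Phi\big)^{1/2}\le\sum_SJ_B\ell_{\xi,S}.$$
Summing (\ref{onexi}) in $S$ and integrating in $\xi$, we get
$$\int_V\A_{B(z)^{-\top}}(F_z)\,|\det B(z)|\,dz\lesssim1 .$$
By (\ref{iso}) and then (\ref{B}), the left side is at least
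$$\K^{-\theta}\int_V\mu(F_z)^{b\theta}|\det B(z)|^{1-\theta}dz\ \ge\ \K^{-\theta}I^{\theta-1}\int_V\mu(F_z)^bdz=(I/\K)^{\theta}.$$
Hence $I\lesssim\K$. \qed

\section{From transversality to extension}

\begin{proposition}\label{ext}
Let $(\Phi,\mu)$ be $(b,\theta,\K)$-transverse. Let $k\ge b$ be an integer and $r'=2k/b$. Then $Ef(z):=\int e(z\cdot\Phi)f\,d\mu$ satisfies
$$\|Ef\|_{L^{2k}(\R^m)}^{2k}\lesssim\K\,\|f\|_{L^r(\mu)}^{2k}.$$
\end{proposition}

\noindent\textit{Proof.} Note that $1<r\le2$. By density we may assume that $f$ is continuous and $\|f\|_{L^r(\mu)}=1$. Let $A$ be the frame given by Proposition \ref{frame} for $g=|f|^rw$, and define $F_z$ by (\ref{Fz}). On $([0,1]^d)^k$, put
$$\Psi(\boldsymbol\xi):=\Phi(\xi^1)+\dots+\Phi(\xi^k),\qquad J:=J_{A^{(k)}}\Psi .$$

\vskip0.2cm

\noindent\textbf{The Jacobian.} The set
$$\Big\{z\in\R^m:\ \sum_{i=1}^k\big|A(\xi^i)^{-\top}\nabla(z\cdot\Phi)(\xi^i)\big|^2\le1\Big\}$$
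has measure $|B^m|/J(\boldsymbol\xi)$, which is infinite if $J(\boldsymbol\xi)=0$. For $z$ in this set, every $\xi^i$ belongs to $F_z$. By Fubini's theorem, every measurable $h\ge0$ satisfies
\begin{equation}\label{fub}
\int\frac{h(\xi^1)\cdots h(\xi^k)}{J(\boldsymbol\xi)}\,d\mu^k(\boldsymbol\xi)\lesssim\int_{\R^m}\Big(\int_{F_z}h\,d\mu\Big)^kdz .
\end{equation}
For $h=1$ the right side is finite, by Proposition \ref{kakeya} and $k\ge b$. Hence $J>0$ for $\mu^k$-almost every $\boldsymbol\xi$.

\vskip0.2cm

\noindent\textbf{The fibers.} The function $(Ef)^k$ is the inverse Fourier transform of the push-forward of $(f\mu)^{\otimes k}$ under $\Psi$. By (\ref{coarea}), this push-forward has density
$$\rho(y)=\int_{Z_\Psi(y)}\frac1J\prod_{i=1}^k\frac{f(\xi^i)w(\xi^i)}{|\det A(\xi^i)|}\ d\vol_{A^{(k)}} .$$
The fiber has volume $\lesssim1$ by Proposition \ref{frame}(2). So Plancherel's theorem, the Cauchy--Schwarz inequality and (\ref{coarea}) give
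\begin{align*}
\|Ef\|_{L^{2k}}^{2k}=\int|\rho|^2
&\lesssim\int\!\!\int_{Z_\Psi(y)}\frac1{J^2}\prod_{i=1}^k\frac{|f(\xi^i)|^2w(\xi^i)^2}{|\det A(\xi^i)|^2}\ d\vol_{A^{(k)}}\,dy\\
&=\int\frac1J\prod_{i=1}^k\frac{|f(\xi^i)|^2w(\xi^i)}{|\det A(\xi^i)|}\ d\mu^k(\boldsymbol\xi).
\end{align*}
Since $|\det A|\ge|f|^rw$, each factor of the last product is at most $|f(\xi^i)|^{2-r}$. By H\"older's inequality,
$$\int_{F_z}|f|^{2-r}d\mu\le\mu(F_z)^{2/r'}=\mu(F_z)^{b/k}.$$
Applying (\ref{fub}) with $h=|f|^{2-r}$, and then Proposition \ref{kakeya}, we conclude that
$$\|Ef\|_{L^{2k}}^{2k}\lesssim\int_{\R^m}\mu(F_z)^b\,dz\lesssim\K .$$
\qed

\begin{remark}
Proposition \ref{kakeya} holds for every real $b$. Parity enters only through the use of Plancherel's theorem above.
\end{remark}

\section{Verification of transversality}

We bound the fundamental forms of $\Phi$ by its area element and by the speed at which its osculating spaces turn. The total amount of turning is bounded because $\Phi$ is algebraic.

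Fix $s\ge2$ and a polynomial map $\Phi$ of degree at most $D$. Let $\mathcal U$ be the open set where the vectors $\partial^\alpha\Phi$, $1\le|\alpha|\le s-1$, are linearly independent. On $\mathcal U$, let $\Pi_l$ be the orthogonal projection onto the span of those with $|\alpha|\le l$, for $0\le l\le s-1$. Thus $\Pi_0=0$. For $1\le l\le s$, define the symmetric $l$-linear form
$$T_l(v_1,\dots,v_l):=(1-\Pi_{l-1})\,\partial_{v_1}\cdots\partial_{v_l}\Phi .$$
At each point of $\mathcal U$ we have two Euclidean norms on $\R^d$,
$$a(v):=|\partial_v\Phi|,\qquad c(v):=\Big(|v|^2+\sum_{l=1}^{s-1}\|\partial_v\Pi_l\|_{HS}^2\Big)^{1/2}.$$
Let $\mathcal J(\xi)$ and $\Theta(\xi)$ be their volume densities. So $\mathcal J$ is the area element of $\Phi$.

\begin{lemma}\label{forms}
\begin{itemize}
\item[(1)] $\int_{\mathcal U\cap[0,1]^d}\Theta\le C(d,m,D,s)$.
\item[(2)] $|T_l(v_1,\dots,v_l)|\le\prod_{j=1}^la(v_j)^{1/l}c(v_j)^{1-1/l}$ for $1\le l\le s$.
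\item[(3)] At each point of $\mathcal U$ there is a basis $X=(X_1,\dots,X_d)$ such that $a_i:=a(X_i)$ and $c_i:=c(X_i)$ satisfy
$$a_i^{1/s}c_i^{1-1/s}=1,\qquad\prod_ia_i=\mathcal J|\det X|,\qquad\prod_ic_i=\Theta|\det X| .$$
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} The function $\Theta$ is the area element of $\xi\mapsto(\xi,\Pi_1,\dots,\Pi_{s-1})$. On $\mathcal U\cap[0,1]^d$, the components of this map are rational functions of bounded degree with values in $[-1,1]$. By the Cauchy--Binet formula, $\Theta$ is at most the sum of the absolute Jacobians of the $d$-tuples of components. Each of these has bounded integral, by the area formula and B\'ezout's theorem. This gives (1).

For (2), let $l\ge2$ and write $\partial_{v_1}\cdots\partial_{v_{l-1}}\Phi=Y+Y'$, where $Y=T_{l-1}(v_1,\dots,v_{l-1})$. The term $Y'$ is a combination, with smooth coefficients, of derivatives of $\Phi$ of orders between $1$ and $l-2$. Hence $(1-\Pi_{l-1})\partial_{v_l}Y'=0$. Since $Y=\Pi_{l-1}Y$, we get
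$$T_l(v_1,\dots,v_l)=(1-\Pi_{l-1})\,\partial_{v_l}Y=(1-\Pi_{l-1})(\partial_{v_l}\Pi_{l-1})\,Y .$$
By induction, $|T_l(v_1,\dots,v_l)|\le a(v_1)c(v_2)\cdots c(v_l)$. By symmetry, any $v_j$ may play the role of $v_1$. The geometric mean of these $l$ bounds is (2).

For (3), take a basis orthogonal for both norms and rescale its vectors. \qed

\begin{proposition}\label{quad}
Let $\Phi_0(\xi)=(\xi,\Q(\xi))$, and let $\mu$ be Lebesgue measure on $[0,1]^d$. If $b>1$ and $\K_b(\Q)<\infty$, then $(\Phi_0,\mu)$ is $(b,\frac2{b+1},C\K_b(\Q))$-transverse, with $C=C(d,n,b)$.
\end{proposition}

\noindent\textit{Proof.} Given $L$, choose $L'\in GL_m(\R)$ with
$$|L'(v,u)|^2=|L(v,u)|^2+|v|^2,\qquad (v,u)\in\R^d\times\R^n .$$
Then $|\det L'|\ge|\det L|$. Apply Lemma \ref{forms} to $\Phi=L'\Phi_0$ with $s=2$. Here $\mathcal U=\R^d$, $a(v)\ge|v|$ and $\A_L(F)=\int_F\mathcal J$.

Fix $\xi$ and let $X$ be the basis in Lemma \ref{forms}(3). Since $a_ic_i=1$, we have
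$$|X_i|\le\min(a_i,c_i)\le1,\qquad|T_2(X_i,X_j)|\le1,\qquad|\det X|=(\mathcal J\Theta)^{-1/2}.$$
Let $\Q(v,v'):=(v^\top Q_1v',\dots,v^\top Q_nv')$. Then $T_2(v,v')=2\,\Gamma\big(\Q(v,v')\big)$, where
$$\Gamma(u):=(1-\Pi_1)L'(0,u).$$
The columns of $d\Phi_0$ and the standard basis of $\{0\}\times\R^n$ form a matrix of determinant $1$. So $\Gamma$, as a map from $\R^n$ to the normal space of $\Phi$, multiplies volume by $|\det L'|/\mathcal J$. Hence every $n\times n$ determinant formed from the vectors $\Q(X_i,X_j)$ is at most $\mathcal J/|\det L'|$ in absolute value. By the Cauchy--Binet formula,
$$\Delta(X)\lesssim\mathcal J/|\det L| .$$
On the other hand $\|X\|\le\sqrt d$, so $|\det X|^{b-1}\lesssim\K_b(\Q)\Delta(X)$. Together these give
$$|\det L|\lesssim\K_b(\Q)\,\mathcal J^{\frac{b+1}2}\,\Theta^{\frac{b-1}2}.$$
Take $b$-th roots and integrate over $F$. By H\"older's inequality and Lemma \ref{forms}(1),
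$$|\det L|^{1/b}\,|F|\lesssim\K_b(\Q)^{1/b}\A_L(F)^{\frac{b+1}{2b}} .$$
This is (\ref{iso}) with $\theta=2/(b+1)$. \qed

\begin{proposition}\label{affine}
Let $\Phi:\R^d\to\R^m$ be a polynomial map of degree at most $D$, and restrict $\mu_\Phi$ to $[0,1]^d$. Then $(\Phi,\mu_\Phi)$ is $(H/d,\,d/m,\,C)$-transverse, with $C=C(d,m,D)$.
\end{proposition}

\noindent\textit{Proof.} The density $w_\Phi$ is an infimum of continuous functions, so it is upper semicontinuous. Apply Lemma \ref{forms} with $s=\kappa_m$. We claim that
\begin{equation}\label{pointwise}
w_\Phi\le\mathcal J^{m/H}\,\Theta^{1-m/H}\qquad\text{on }\mathcal U,
\end{equation}
and that $w_\Phi=0$ off $\mathcal U$.

Consider a non-zero determinant in (\ref{aff}). For each $l<s$ it has as many columns of order $l$ as there are multi-indices of length $l$, so it contains each of them exactly once. This shows that $w_\Phi=0$ off $\mathcal U$.

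On $\mathcal U$, use the basis $X$ of Lemma \ref{forms}(3). By column operations, we may replace each column of order $l$ by its image under $1-\Pi_{l-1}$. By Lemma \ref{forms}(2), the column with multi-index $\alpha$, $|\alpha|=l$, then has length at most
$$\prod_i\big(a_i^{1/l}c_i^{1-1/l}\big)^{\alpha_i}.$$
Put
$$\lambda_l:=\Big(\prod_ia_i\Big)^{1/d}\Big(\prod_ic_i\Big)^{(l-1)/d}.$$
For $l<s$, the average of $\alpha_i$ over $|\alpha|=l$ is $l/d$. So the geometric mean of the bounds for the columns of order $l$ is $\lambda_l$. For $l=s$, each bound equals $1=\lambda_s$. By Hadamard's inequality and homogeneity in $X$,
$$\big(w_\Phi|\det X|\big)^{H/d}\le\prod_{j=1}^m\lambda_{\kappa_j}=\big(\mathcal J|\det X|\big)^{m/d}\big(\Theta|\det X|\big)^{(H-m)/d}.$$
This proves (\ref{pointwise}).

Now apply (\ref{pointwise}) to $L\Phi$. This map has degree at most $D$, its density is $w_{L\Phi}=|\det L|^{d/H}w_\Phi$, and its area over $F$ is at most $\A_L(F)$. By H\"older's inequality and Lemma \ref{forms}(1),
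$$|\det L|^{d/H}\mu_\Phi(F)\lesssim\A_L(F)^{m/H}.$$
Raising this to the power $H/m$ gives (\ref{iso}). \qed

\section{Stein--Tomas inequalities}

\noindent\textit{Proof of Theorem \ref{th1}.} The lower bound is Lemma \ref{knapp}(1). For the upper bound, write $q=2k$ and $b=q/r'$, so that $b\le k$. We may assume $\K_b(\Q)<\infty$, and then $b>1$ by Lemma \ref{knapp}(2). Now combine Propositions \ref{quad} and \ref{ext}. \qed

\vskip0.3cm

\noindent\textit{Proof of Corollary \ref{cor1}.} Parts (1) and (2) follow from Theorem \ref{th1} and Lemma \ref{knapp}.

For (3), let $\|M\|\le1$. The least singular value of $M$ is at least $|\det M|$, and the $Q_j$ are linearly independent. So the set (\ref{dual}) lies in a ball $B_R$ with $R\lesssim_{\Q}|\det M|^{-2}$. Testing the local estimate on the Knapp example gives $\K_{q/2+\epsilon}(\Q)<\infty$ for every $\epsilon>0$. Hence $q\ge2b(\Q)$, and (1) applies. \qed

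\vskip0.3cm

\noindent\textit{Proof of Theorem \ref{th2}.} By density we may assume that $f$ is compactly supported. Translations and dilations of $\xi$ preserve the degree of $\Phi$, and by (\ref{aff}) they preserve the measure $\Phi_*\mu_\Phi$. So we may assume that $f$ is supported in $[0,1]^d$. Now combine Propositions \ref{affine} and \ref{ext}, with $b=H/d$. \qed

\begin{remark}
Interpolating with the trivial $L^1\to L^\infty$ bound gives the uniform estimate $L^r(\mu_\Phi)\to L^q$ on the line $q=Hr'/d$, for every real $q\ge2\lceil H/d\rceil$.

No estimate holds with $q<Hr'/d$ unless $\mu_\Phi=0$. Indeed, let $\xi_0$ be a Lebesgue point of $w_\Phi$ with $w_\Phi(\xi_0)>0$. By Taylor's theorem, $\Phi(B(\xi_0,\delta))$ lies in a box of volume $\lesssim_{\Phi,\xi_0}\delta^H$. Testing on the characteristic function of $B(\xi_0,\delta)$ and letting $\delta\to0$ gives $q\ge Hr'/d$.
\end{remark}

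\end{document}
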